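\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ur}{\mathrm{ur}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
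\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fr}{Fr}

\begin{document}

\title[The inverse problem for Tate--Shafarevich groups]
{The inverse problem \\ for Tate--Shafarevich groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, over any given global function field, every finite abelian group
is the Tate--Shafarevich group of an abelian variety. More generally, over a
Galois extension of global function fields every finite module for the Galois
group occurs in this way. Groups of the form $N\times N$ are realised by
principally polarised abelian varieties. Over any given number field we prove
that every finite abelian $p$-group is the $p$-primary part of a
Tate--Shafarevich group. All results are unconditional.
\end{abstract}
\maketitle

\section{Introduction}\noindent
Let $K$ be a global field, and let $A$ be an abelian variety over $K$. The
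Tate--Shafarevich group
\[
  \Sha(A/K)=\ker\Big(H^1(K,A)\longrightarrow \prod_v H^1(K_v,A)\Big)
\]
classifies the torsors under $A$ that have a point over every completion of $K$.
It is conjectured to be finite, and it is related to the Mordell--Weil group
$A(K)$ much as the class group of a number field is related to the unit group.
It is an old open problem whether every finite abelian group is a class group.
The present paper is about the corresponding problem for abelian varieties.

\begin{question}\label{qn:main}
Given a global field $K$, which finite abelian groups are isomorphic to
$\Sha(A/K)$ for some abelian variety $A$ over $K$?
\end{question}\noindent
Earlier work has gone in two directions. The first concerns the order of
$\Sha(A/K)$ modulo squares. Suppose that the group is finite. If $A$ is an
elliptic curve, then by a theorem of Cassels \cite{Cas} it has the form
$N\times N$. If $A$ is principally polarised, then by work of Poonen and Stoll
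\cite{PS} it has the form $N\times N$ or $N\times N\times\Z/2\Z$. Stein
\cite{Stein} showed that without a principal polarisation the order can be $p$
times a square for each odd prime number $p<25000$, and conjectured that over
$\Q$ every square-free number occurs as the square-free part of the order.
Keil \cite{Keil} gave examples in dimension $2$, and Konstantinou \cite{Kon}
proved the conjecture. His theorem leaves the square factor undetermined, even
at the primes that divide the square-free part.

The second direction concerns subgroups. Shnidman and Weiss \cite{SW} showed that
for every prime number $p$ there is a geometrically simple abelian variety $A$
over $\Q$ with $\Sha(A/\Q)[p]\neq 0$, and Flynn and Shnidman \cite{FS} showed
that this group can be arbitrarily large. Over a given global function field of
odd characteristic, it was recently proven in \cite{Arb} that every finite
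abelian group of order prime to the characteristic embeds in the
Tate--Shafarevich group of an elliptic curve. The exact structure of the group
has been computed for many constant elliptic curves by Creutz and Voloch
\cite{CV}.

Our first result, with $F=K$, answers Question \ref{qn:main} for all global
function fields: every finite abelian group occurs. It shows that there is no
restriction on the Galois module structure either.

\begin{theorem}\label{thm:ff}
Let $F/K$ be a finite Galois extension of global function fields, let $G$ be its
Galois group, and let $M$ be a finite $\Z[G]$-module. Then there is an abelian
variety $A$ over $K$ such that $\Sha(A/F)$ is isomorphic to $M$ as a
$\Z[G]$-module.
\end{theorem}\noindent
The theorem prescribes the entire Tate--Shafarevich group, including its part at
the characteristic. A version that also prescribes an action of a ring of
endomorphisms will be proven as Theorem \ref{thm:ffStronger}. From that version
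we deduce the following in Section \ref{sec:pp}.

\begin{theorem}\label{thm:pp}
Let $K$ be a global function field, and let $N$ be a finite abelian group. Then
there is a principally polarised abelian variety $A$ over $K$ with
$\Sha(A/K)\cong N\times N$.
\end{theorem}\noindent
Thus for groups of odd order the restriction of Poonen and Stoll is the only
one. We do not treat the groups $N\times N\times \Z/2\Z$ in the principally
polarised setting.

Over number fields we answer Question \ref{qn:main} one prime at a time. The
analogous statement for class groups is due to Yahagi \cite{Yah}.

\begin{theorem}\label{thm:nf}
Let $K$ be a number field, let $p$ be a prime number, and let $M$ be a finite
abelian $p$-group. Then there is an abelian variety $A$ over $K$ such that
$A(K)$ is finite and $\Sha(A/K)[p^\infty]\cong M$.
\end{theorem}\noindent
The finiteness of $\Sha(A/K)[p^\infty]$ is part of the conclusion. We obtain no
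information on the other primary parts, not even their finiteness, so that
Question \ref{qn:main} itself remains open for number fields.

The difficulty in Theorem \ref{thm:ff} is to control all prime numbers at once.
We do this by converting Tate--Shafarevich groups into Mordell--Weil groups.
Suppose that $0\to A\to B\to X\to 0$ is an exact sequence of abelian varieties,
that $B\to X$ is surjective on all local points, and that $\Sha(B/F)$ is trivial.
Then $\Sha(A/F)$ is the cokernel of $B(F)\to X(F)$. This is a case of the
visibility principle of Cremona and Mazur \cite{CM}, and Stein \cite{Stein}
applied that principle to kernels of trace maps. The new ingredient is a large
supply of varieties $B$: we show that every constant abelian variety is a
quotient of one with trivial Tate--Shafarevich group. These varieties are, up to
duality, the locally projective ones of Centeleghe and Stix \cite{CS}. Trace maps
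and Lang isogenies then allow us to prescribe the image of $B(F)$ in $X(F)$. The
resulting varieties $A$ are isotrivial, and in general they are far from simple.

For Theorem \ref{thm:nf} we construct two twists of a power of an elliptic curve
with complex multiplication that both have trivial Selmer group at $p$, and whose
local conditions differ at exactly one place. We then glue them along a common
finite subgroup. The control of Selmer groups by twisting follows the method of
Mazur and Rubin \cite{MR04,MR18}, and quotients of products were used to produce
non-square orders by Keil \cite{Keil}.

The paper is organised as follows. Section \ref{sec:prelims} contains
preliminaries. In Section \ref{sec:trivial} we construct constant abelian
varieties with trivial Tate--Shafarevich group. We use them in Section
\ref{sec:ff} to prove Theorem \ref{thm:ff}, and Section \ref{sec:pp} deals with
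polarisations. Sections \ref{sec:twists} and \ref{sec:nf}, which depend only on
Section \ref{sec:prelims}, contain the proof of Theorem \ref{thm:nf}.

\section{Preliminaries}\label{sec:prelims}\noindent
In this section we fix notation and state the standard results that we need. The
dual of an abelian variety $A$ is denoted by $A^\vee$, and the Cartier dual of a
finite commutative group scheme $Z$ by $Z^D$. Homomorphisms are defined over the
ground field.

\subsection{Weil restriction and twisting}\label{subsec:Weil}
Let $L/K$ be a finite separable extension of global fields, and let $B$ be an
abelian variety over $L$. Then $\Res_{L/K}B$ is an abelian variety over $K$, and
by \cite[\S1]{Mil72} we have
\begin{equation}\label{eq:Shapiro}
  (\Res_{L/K}B)(K)=B(L),\qquad \Sha(\Res_{L/K}B/K)\cong\Sha(B/L).
\end{equation}
For an abelian variety $X$ over $K$ there is a trace map
$\Tr\colon\Res_{L/K}X_L\to X$. Over a separable closure of $K$ it becomes the sum
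map $X^{[L:K]}\to X$.

Suppose that $L/K$ is Galois with group $G$. Then $(\Res_{L/K}B)_L$ is the product
of the conjugates $gB$ for $g\in G$, and the $G$-module $(\Res_{L/K}B)(L)$ is
$\Z[G]\otimes B(L)$, with $G$ acting on the first factor. By transport of
structure, the groups $\Sha(gB/L)$ are all isomorphic. If $\varphi\colon B\to X_L$
is a homomorphism, then the base change to $L$ of $\Tr\circ\Res_{L/K}\varphi$ is
the sum of the conjugates $g\varphi\colon gB\to X_L$.

Let $\cO$ be a commutative ring acting on an abelian variety $X$ over $K$, and let
$\Lambda$ be a free $\cO$-module of finite rank on which the absolute Galois group
$G_K$ acts through a finite quotient. Then there is an abelian variety
$\Lambda\otimes_{\cO}X$ over $K$, a twist of a power of $X$, whose points over a
separable closure $K^{\mathrm s}$ form the module
$\Lambda\otimes_{\cO}X(K^{\mathrm s})$ with the diagonal action. It is functorial
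in $\Lambda$ and $X$; see \cite{MRS}. An unadorned tensor product is over $\Z$.

\subsection{Tate--Shafarevich groups in exact sequences}\label{subsec:fibrations}
For an abelian variety $A$ over a global field $K$, the Cassels--Tate pairing
\begin{equation}\label{eq:CT}
  \Sha(A/K)\times\Sha(A^\vee/K)\longrightarrow\Q/\Z
\end{equation}
has the maximal divisible subgroups as its kernels; see
\cite[Theorem I.6.13 and \S III.9]{ADT}.

We call a homomorphism of abelian varieties a \emph{fibration} if it is surjective
and its scheme-theoretic kernel is an abelian variety. A composition of fibrations
is a fibration. If $\varphi\colon B\to X$ is a fibration and $\psi\colon B'\to X$
is any homomorphism, then $\varphi+\psi\colon B\times B'\to X$ is a fibration,
since its kernel is an extension of $B'$ by $\ker\varphi$. A homomorphism $B\to X$
over a global field $F$ is \emph{locally surjective} if $B(F_w)\to X(F_w)$ is
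surjective for every place $w$ of $F$.

\begin{lemma}\label{lem:coker}
Let $F/K$ be a finite Galois extension of global fields, let $G$ be its Galois
group, and let $\varphi\colon B\to X$ be a fibration over $K$ with kernel $A$.
Suppose that $\varphi_F$ is locally surjective, and that $\Sha(B/F)=0$. Then the
connecting homomorphism induces an isomorphism
$X(F)/\varphi(B(F))\to\Sha(A/F)$ of $\Z[G]$-modules.
\end{lemma}

\begin{proof}
Since $\varphi$ is smooth and surjective, there is an exact sequence
\[
  B(F)\longrightarrow X(F)\stackrel{\delta}{\longrightarrow}H^1(F,A)
  \longrightarrow H^1(F,B)
\]
of $\Z[G]$-modules, and a similar one over each completion. The local connecting
maps vanish by hypothesis, so the image of $\delta$ lies in $\Sha(A/F)$.
Conversely, $\Sha(A/F)$ maps to $\Sha(B/F)=0$, so it lies in the image of $\delta$.
\end{proof}

\subsection{Selmer structures}\label{subsec:Selmer}
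Let $K$ be a number field, and let $Z$ be a finite $G_K$-module. If $v$ is a finite
place that does not divide $\#Z$ and at which $Z$ is unramified, then the unramified
subgroups $H^1_{\ur}(K_v,Z)$ and $H^1_{\ur}(K_v,Z^D)$ are each other's annihilators
under the local Tate pairing $\langle\,,\rangle_v$, and
\begin{equation}\label{eq:localorders}
\begin{aligned}
  \#H^1_{\ur}(K_v,Z)&=\#H^0(K_v,Z),\\
  \#H^1(K_v,Z)&=\#H^0(K_v,Z)\cdot\#H^0(K_v,Z^D).
\end{aligned}
\end{equation}
For $x\in H^1(K,Z)$ and $y\in H^1(K,Z^D)$ one has the reciprocity law
$\sum_v\langle x_v,y_v\rangle_v=0$.

A \emph{Selmer structure} $\cL$ on $Z$ is a family of subgroups
$\cL_v\subset H^1(K_v,Z)$ that are equal to $H^1_{\ur}(K_v,Z)$ for almost all $v$.
Its \emph{Selmer group} $\Sel_{\cL}$ consists of the $x\in H^1(K,Z)$ with
$x_v\in\cL_v$ for all $v$. The \emph{dual Selmer group}
$\Sel^*_{\cL}\subset H^1(K,Z^D)$ is defined in the same way by the annihilators
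of the $\cL_v$. We use two consequences of Poitou--Tate duality
\cite[Theorems 8.6.10 and 8.7.9]{NSW}. The first is the Greenberg--Wiles formula
\begin{equation}\label{eq:GW}
  \frac{\#\Sel_{\cL}}{\#\Sel^*_{\cL}}
  =\frac{\#H^0(K,Z)}{\#H^0(K,Z^D)}\prod_v\frac{\#\cL_v}{\#H^0(K_v,Z)}.
\end{equation}
The second is that if $\Sel^*_{\cL}=0$, and if $\cL'$ is a Selmer structure with
$\cL_v\subset\cL'_v$ for all $v$, then there is an exact sequence
\begin{equation}\label{eq:PT}
  0\longrightarrow\Sel_{\cL}\longrightarrow\Sel_{\cL'}\longrightarrow
  \bigoplus_v\cL'_v/\cL_v\longrightarrow 0.
\end{equation}

Suppose that $Z$ is the kernel of an isogeny $\varphi\colon B\to B'$ of abelian
varieties over $K$. Then the groups
\[
  \cL_v(Z,B)=\ker\big(H^1(K_v,Z)\to H^1(K_v,B)\big)
\]
form a Selmer structure. The group $\cL_v(Z,B)$ is the image of $B'(K_v)$ under the
connecting map, and it equals $H^1_{\ur}(K_v,Z)$ if $v$ is a finite place of good
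reduction not dividing $\#Z$. The Selmer group, which we denote by $\Sel(Z,B)$,
fits into an exact sequence
\begin{equation}\label{eq:descent}
  0\longrightarrow B'(K)/\varphi(B(K))\longrightarrow\Sel(Z,B)\longrightarrow
  \Sha(B/K)[\varphi]\longrightarrow 0.
\end{equation}
By local duality for abelian varieties \cite[\S I.3]{ADT}, the dual Selmer group is
the Selmer group of the dual isogeny $\varphi^\vee$.

\section{Constant abelian varieties with trivial Tate--Shafarevich group}
\label{sec:trivial}\noindent
In this section $F$ is a global function field of characteristic $p$ with constant
field $k$, the curve $C$ is its smooth projective model over $k$, and $J_F$ is the
Jacobian of $C$. The aim of the section is the following result.

\begin{proposition}\label{prop:cover}
Let $X$ be an abelian variety over $k$. Then there are an abelian variety $P$ over
$k$ with $\Sha(P_F/F)=0$ and a fibration $P\to X$ over $k$.
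\end{proposition}\noindent
Let $Y$ be an abelian variety over $k$. Since $C$ has a divisor of degree $1$, the
Albanese property of $J_F$ gives
\begin{equation}\label{eq:MW}
  Y(F)=Y(C)\cong Y(k)\oplus\Hom(J_F,Y).
\end{equation}
By a theorem of Milne \cite{Mil68}, the group $\Sha(Y_F/F)$ is finite and is
isomorphic to $H^1(C,Y)$.

\begin{lemma}\label{lem:count}
Let $P$ be an abelian variety over $k$, and let $\ell$ be a prime number, possibly
equal to $p$. Then we have
\[
  \#\Sha(P^\vee_F/F)[\ell]\leq
  \frac{\#\Hom(P[\ell],J_F[\ell])}{\#\big(\Hom(P,J_F)\otimes\Z/\ell\Z\big)}.
\]
\end{lemma}

\begin{proof}
We use flat cohomology. Put $Y=P^\vee$ and $Z=Y[\ell]$, so that $Z^D=P[\ell]$.
The direct image of $Z$ along $C\to\operatorname{Spec}k$ is $Z$, and by
\cite[Proposition III.4.16]{Mil80} the first higher direct image is the sheaf of
homomorphisms from $Z^D$ to the Picard scheme of $C$. Hence there is an exact
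sequence
\[
  0\longrightarrow H^1(k,Z)\longrightarrow H^1(C,Z)\longrightarrow
  \Hom(P[\ell],J_F[\ell]).
\]
By Lang's theorem we have $H^1(k,Z)\cong Y(k)/\ell Y(k)$. On the other hand, the
Kummer sequence
\[
  0\longrightarrow Y(C)/\ell Y(C)\longrightarrow H^1(C,Z)\longrightarrow
  H^1(C,Y)[\ell]\longrightarrow 0
\]
is exact. The lemma follows by comparing orders, using \eqref{eq:MW} and the
isomorphisms $\Hom(J_F,Y)\cong\Hom(P,J_F^\vee)\cong\Hom(P,J_F)$.
\end{proof}\noindent
We will make the bound in Lemma \ref{lem:count} equal to $1$ by choosing $P$ with
free Tate modules. Let $S_1,\dots,S_m$, with $m\geq1$, be pairwise non-isogenous
simple abelian varieties over $k$, and let $\cA$ be the class of abelian varieties
over $k$ that are isogenous to products of the $S_i$. It is closed under duality.
Let $f_i$ be the minimal polynomial of the Frobenius endomorphism of $S_i$, and put
$f=\prod_if_i$. The $f_i$ are distinct and irreducible. Write $\#k=p^r$.

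For $\ell\neq p$, put $\cD_\ell=\Z_\ell[x]/(f)$, and for $Y\in\cA$ let $T_\ell Y$
be the Tate module, with $x$ acting as Frobenius. Let $\cD$ be the Dieudonn\'e ring
of $k$, let $\cF\in\cD$ be its Frobenius element, and let $\cD_p$ be the image of
$\cD$ in $\cD[1/p]/(f(\cF^r))$. Let $T_pY$ be the contravariant Dieudonn\'e module
of $Y^\vee[p^\infty]$. Then for every prime number $\ell$ we have a covariant
functor $T_\ell$ from $\cA$ to the category of $\cD_\ell$-modules. The submodules of
finite index of $T_\ell Y$ correspond to the isogenies to $Y$ of $\ell$-power
degree, and for $Y$, $Y'\in\cA$ we have
\begin{align}
  \Hom(Y[\ell],Y'[\ell])&\cong
  \Hom_{\cD_\ell}(T_\ell Y,T_\ell Y'/\ell T_\ell Y'),\label{eq:finite}\\
  \Hom(Y,Y')\otimes\Z_\ell&\cong\Hom_{\cD_\ell}(T_\ell Y,T_\ell Y').\label{eq:Tate}
\end{align}
The second isomorphism is Tate's theorem \cite{Tate,WM}. The next lemma is, up to
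duality, the construction of balanced abelian varieties in \cite[\S2]{CS}. We
recall the argument.

\begin{lemma}\label{lem:free}
There is a non-zero $P\in\cA$ such that $T_\ell P$ is free over $\cD_\ell$ for
every prime number $\ell$.
\end{lemma}

\begin{proof}
Put $s_i=2\dim S_i/\deg f_i$. By \cite[\S2.3]{CS}, for $\ell\neq p$ the module
$T_\ell S_i\otimes\Q$ is free of rank $s_i$ over $\Q_\ell[x]/(f_i)$, and
$T_p(S_i^r)\otimes\Q$ is free of rank $s_i$ over $\cD[1/p]/(f_i(\cF^r))$. Put
$s=\prod_is_i$ and $P_0=\prod_iS_i^{rs/s_i}$. By the Chinese remainder theorem,
$T_\ell P_0\otimes\Q$ is free over $\cD_\ell\otimes\Q$ for every $\ell$. Hence
$T_\ell P_0$ has a free $\cD_\ell$-submodule of finite index. For almost all
$\ell$ the ring $\cD_\ell$ is a product of discrete valuation rings, and then
$T_\ell P_0$ is itself free. Choosing free submodules at the remaining primes, we
obtain an isogeny $P\to P_0$ with $P$ as required.
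\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cover}]
Choose the $S_i$ such that $\cA$ contains $X$ and $J_F$, and let $P_1$ be a variety
as in Lemma \ref{lem:free}. Let $\varphi_1,\dots,\varphi_e$ generate the group
$\Hom(P_1,X)$, put $P=P_1^e$, and let $\varphi\colon P\to X$ be the sum of the
$\varphi_i$.

Let $\ell$ be a prime number. Since $T_\ell P_1$ is free and non-zero, every element
of $T_\ell X$ lies in the image of a $\cD_\ell$-linear map $T_\ell P_1\to T_\ell X$.
By \eqref{eq:Tate}, such a map is a $\Z_\ell$-linear combination of the
$T_\ell\varphi_i$. Therefore $T_\ell\varphi$ is surjective for all $\ell$, and in
particular $\varphi$ is surjective. Let $P'$ be the largest abelian subvariety of
$\ker\varphi$. The isogeny $P/P'\to X$ is surjective on all $T_\ell$, so it is an
isomorphism. Thus $\varphi$ is a fibration.

Since $T_\ell P$ is free, \eqref{eq:finite} and \eqref{eq:Tate} give
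\[
  \Hom(P[\ell],J_F[\ell])\cong
  \Hom_{\cD_\ell}(T_\ell P,T_\ell J_F)\otimes\Z/\ell\Z
  \cong\Hom(P,J_F)\otimes\Z/\ell\Z
\]
for all $\ell$. By Lemma \ref{lem:count} we therefore have $\Sha(P^\vee_F/F)=0$.
The finite group $\Sha(P_F/F)$ is dual to it under \eqref{eq:CT}, so it is trivial
as well.
\end{proof}

\section{Realisation over function fields}\label{sec:ff}\noindent
In this section we prescribe the images of Mordell--Weil groups under fibrations,
and then prove Theorem \ref{thm:ff}. As before, $F$ is a global function field of
characteristic $p$ with constant field $k$.

\begin{lemma}\label{lem:local}
Let $L/F$ be a finite separable extension, let $P\to X$ be a fibration over $k$,
and let $\varphi$ be the composition
\[
  \Res_{L/F}P_L\longrightarrow\Res_{L/F}X_L\stackrel{\Tr}{\longrightarrow}X_F.
\]
Then $\varphi$ is a fibration, and it is surjective on $F_w$-points for every place
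$w$ of $F$ that is unramified in $L$.
\end{lemma}

\begin{proof}
Over a separable closure of $F$, the map $\varphi$ is the base change of the
fibration $P^{[L:F]}\to X$, which proves the first assertion. Let $w$ be unramified
in $L$, and let $\cO_w$ be the valuation ring of $F_w$. The integral closure of
$\cO_w$ in $L\otimes_FF_w$ is finite \'etale over $\cO_w$. Hence $\varphi$ extends
to a homomorphism of abelian schemes over $\cO_w$, which after a finite \'etale base
change is again the constant map $P^{[L:F]}\to X$. Its fibre over any point of
$X(F_w)=X(\cO_w)$ is therefore a torsor under an abelian scheme over $\cO_w$. Such a
torsor has a section, by Lang's theorem and Hensel's lemma.
\end{proof}

\begin{proposition}\label{prop:image}
Let $n\geq2$ be an integer. Then there is an abelian variety $J$ over $k$ such that
the following holds for every abelian variety $X$ over $k$ with $\Hom(J,X)=0$.
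We have $X(F)=X(k)$, and for every subgroup $H$ of $X(k)$ that contains $nX(k)$
there is a locally surjective fibration $\varphi\colon B\to X_F$ over $F$ with
$\Sha(B/F)=0$ and $\varphi(B(F))=H$.
\end{proposition}

\begin{proof}
Let $L_1/F$ be defined by a separable polynomial of degree $n$ that is Eisenstein at
some place. By weak approximation there is a monic polynomial of degree $n$ over $F$
that has $n$ distinct roots in $F_w$ for each place $w$ that ramifies in $L_1$, and
that is Eisenstein at some other place. Let $L_2/F$ be the extension that it
defines. Both extensions are separable of degree $n$, and no place ramifies in both.
Each is totally ramified somewhere, so both have constant field $k$. We take
$J=J_F\times J_{L_1}\times J_{L_2}$.

Let $X$ and $H$ be as in the statement. By \eqref{eq:MW} we have
$X(F)=X(L_1)=X(L_2)=X(k)$. For $i=1$, $2$, Proposition \ref{prop:cover} applied to
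$L_i$ provides a fibration $P_i\to X$ with $\Sha((P_i)_{L_i}/L_i)=0$. Put
$B_i=\Res_{L_i/F}(P_i)_{L_i}$, and let $\varphi_i\colon B_i\to X_F$ be as in Lemma
\ref{lem:local}. We have $\Sha(B_i/F)=0$ by \eqref{eq:Shapiro}, and
\[
  \varphi_i(B_i(F))\subset\Tr(X(L_i))=\Tr(X(k))=nX(k)\subset H.
\]

Next, put $X'=X/H$. The Lang isogeny $\Fr-1\colon X\to X$ has kernel $X(k)$, so it
induces an isogeny $\rho\colon X'\to X$. The image in $X'$ of a point
$x\in X(\bar k)$ is $k$-rational if and only if $(\Fr-1)x\in H$. Since $\Fr-1$ is
surjective on $X(\bar k)$, it follows that $\rho(X'(k))=H$. Let $P_0\to X'$ be a
fibration with $\Sha((P_0)_F/F)=0$, put $B_0=(P_0)_F$, and let
$\varphi_0\colon B_0\to X_F$ be the composition with $\rho$. We have $X'(F)=X'(k)$
by \eqref{eq:MW}, and $P_0(k)\to X'(k)$ is surjective by Lang's theorem. Hence
$\varphi_0(B_0(F))=H$.

Now put $B=B_0\times B_1\times B_2$ and $\varphi=\varphi_0+\varphi_1+\varphi_2$. Then
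$\Sha(B/F)=0$ and $\varphi(B(F))=H$. The map $\varphi$ is a fibration because
$\varphi_1$ is one. It is locally surjective by Lemma \ref{lem:local}, because every
place is unramified in $L_1$ or in $L_2$.
\end{proof}

\begin{lemma}\label{lem:point}
Let $J$ be an abelian variety over $k$, and let $n$ be a positive integer. Then there
is an abelian variety $Y$ over $k$ such that $\Hom(J,Y)=0$ and such that $Y(k)$ has a
quotient isomorphic to $\Z/n\Z$.
\end{lemma}

\begin{proof}
Let $k'/k$ be a finite extension, of cardinality $q'$, so large that there are more
than $\dim J$ integers $a$ with $|a|\leq2\sqrt{q'}$ and $a\equiv q'+1\bmod pn^2$.
These integers are prime to $p$, so by \cite[Theorem 4.1]{Wat} each is the trace of
Frobenius of an elliptic curve over $k'$. The curves are pairwise non-isogenous, so
one of them, say $E$, satisfies $\Hom(J_{k'},E)=0$. The group $E(k')$ is generated by
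two elements and has order divisible by $n^2$, so its exponent is divisible by $n$.
Thus $Y=\Res_{k'/k}E$ has the required properties.
\end{proof}\noindent
Theorem \ref{thm:ff} is the case $\cO=\Z$ of the following statement.

\begin{theorem}\label{thm:ffStronger}
Let $F/K$ be a finite Galois extension of global function fields, let $G$ be its
Galois group, let $\cO$ be a non-zero ring that is free of finite rank over $\Z$, and
let $M$ be a finite $\cO[G]$-module. Then there are an abelian variety $A$ over $K$
and a ring homomorphism $\cO\to\End A$ such that $\Sha(A/F)\cong M$ as
$\cO[G]$-modules.
\end{theorem}

\begin{proof}
Let $k$ be the constant field of $F$, let $n\geq2$ annihilate $M$, and let $J$ be as
in Proposition \ref{prop:image}. Taking a power of the variety in Lemma
\ref{lem:point}, we obtain an abelian variety $Y$ over $k$ with $\Hom(J,Y)=0$ and a
surjective group homomorphism $Y(k)\to M$. Put
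\[
  X=\cO\otimes\Res_{F/K}Y_F.
\]
This is an abelian variety over $K$ on which $\cO$ acts by left multiplication. We
have $X(F)\cong\cO[G]\otimes Y(k)$, so there is a surjection $X(F)\to M$ of
$\cO[G]$-modules. Let $H$ be its kernel.

The variety $X_F$ is a product of conjugates of $Y_F$. Hence it is the base change of
an abelian variety $X_0$ over $k$ that is a product of conjugates of $Y$ under
automorphisms of $k$. Each of these is isogenous to $Y$ by a power of the relative
Frobenius, so $\Hom(J,X_0)=0$. The subgroup $H$ of $X(F)=X_0(k)$ contains $nX_0(k)$.
Proposition \ref{prop:image} therefore gives a locally surjective fibration
$\varphi\colon B\to X_F$ with $\Sha(B/F)=0$ and $\varphi(B(F))=H$.

Put $\tilde B=\cO\otimes\Res_{F/K}B$, and let $\Phi\colon\tilde B\to X$ be the
$\cO$-linear extension of $\Tr\circ\Res_{F/K}\varphi$. Choose a $\Z$-basis of $\cO$
that contains $1$. By Section \ref{subsec:Weil}, the variety $\tilde B_F$ is a product
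of conjugates $gB$, and $\Phi_F$ is the sum of the maps $a\circ g\varphi$, where $a$
runs over the basis and $g$ over $G$. It follows that $\Sha(\tilde B/F)=0$. One of the
summands is $\varphi$, so $\Phi$ is a fibration and $\Phi_F$ is locally surjective.
Finally, $\Phi(\tilde B(F))$ is the $\cO[G]$-submodule generated by $H$, which is $H$.

The abelian variety $A=\ker\Phi$ is stable under $\cO$, and Lemma \ref{lem:coker}
gives an isomorphism $M\cong X(F)/H\to\Sha(A/F)$ of $\Z[G]$-modules. It is
$\cO$-linear by functoriality of the connecting homomorphism.
\end{proof}

\section{Principal polarisations}\label{sec:pp}\noindent
In this section we prove Theorem \ref{thm:pp}. We use a form of Zarhin's trick
\cite{Zar} in which a CM field takes the place of the quaternions.

\begin{lemma}\label{lem:Zarhin}
Let $\ell_1$ and $\ell_2$ be distinct prime numbers that are $3$ modulo $4$, let $\cO$
be the ring of integers of $\Q(\sqrt{-\ell_1},\sqrt{-\ell_2})$, and let $A$ be an
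abelian variety over a field, with an action of $\cO$. Then $A\times A^\vee$ has a
principal polarisation.
\end{lemma}

\begin{proof}
Put $\alpha_i=\sqrt{-\ell_i}$. Starting from any polarisation $\lambda_0$ of $A$,
define polarisations
$\lambda_i=\ell_i\lambda_{i-1}+\alpha_i^\vee\lambda_{i-1}\alpha_i$ for $i=1$, $2$.
Then $\lambda=\lambda_2$ satisfies $\lambda\alpha_i=-\alpha_i^\vee\lambda$ for both
$i$, and hence $\lambda a=\bar a^\vee\lambda$ for all $a\in\cO$, where the bar denotes
complex conjugation.

Let $m$ be a positive integer that annihilates $\ker\lambda$, so that $m\lambda^{-1}$
is a homomorphism. The field $\Q(\alpha_1,\alpha_2)$ is unramified over its real
subfield at all finite places, so every unit of the real subfield is a norm modulo
$m$. Choose $a\in\cO$ with $\bar aa\equiv-1\bmod m\cO$. Then the matrices
\[
  \mu=\begin{pmatrix}\lambda&\bar a^\vee\\ \bar a&(1+\bar aa)\lambda^{-1}\end{pmatrix},
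  \qquad
  \psi=\begin{pmatrix}1&-a\\0&\lambda\end{pmatrix}
\]
define a homomorphism $\mu\colon A\times A^\vee\to A^\vee\times A$ and an isogeny
$\psi\colon A\times A\to A\times A^\vee$. Multiplying out, one finds
$\psi^\vee\mu\psi=\lambda\times\lambda$. Thus the pull-back of $\mu$ along an isogeny
is a polarisation, so $\mu$ is one too. Since $\deg\psi=\deg\lambda$, we have
$\deg\mu=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pp}]
Choose distinct prime numbers $\ell_1$ and $\ell_2$ that are $-1$ modulo $8\cdot\#N$,
and let $\cO$ be as in Lemma \ref{lem:Zarhin}. Every prime divisor $\ell$ of $\#N$
splits completely in $\cO$, so there is a ring homomorphism $\cO\to\Z_\ell$. These
homomorphisms make $N$ into an $\cO$-module. By Theorem \ref{thm:ffStronger} with
$F=K$, there is an abelian variety $A$ over $K$ with an action of $\cO$ and with
$\Sha(A/K)\cong N$. The group $\Sha(A^\vee/K)$ has finite exponent, since $A^\vee$ is
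isogenous to $A$, so by \eqref{eq:CT} it is dual to $N$. Hence
$\Sha(A\times A^\vee/K)\cong N\times N$, and $A\times A^\vee$ has a principal
polarisation by Lemma \ref{lem:Zarhin}.
\end{proof}

\section{A family of twists}\label{sec:twists}\noindent
We now turn to number fields. In this section we introduce the abelian varieties that
will be glued in Section \ref{sec:nf}, and compute their local conditions. The
following notation is used in both sections.

\begin{notation}\label{not:nf}
Let $p$ be a prime number, let $j\geq1$, and put $n=p^j$. Let $\cO=\Z[\pi]$, where
$\pi^2-\pi+p=0$. This is an imaginary quadratic order in which $\pi\bar\pi=p$ and
$\pi+\bar\pi=1$, so that $\cO/\pi^i\cO\cong\Z/p^i\Z$ for all $i$. We define a free
$\cO$-module $\Lambda$ and a finite group $\Gamma=\langle\sigma,\tau\rangle$ of
automorphisms of $\Lambda$ as follows.
\begin{itemize}[leftmargin=*]
\item If $p$ is odd, then $\Lambda=\cO$, and $\sigma=-1$ and $\tau=1$.
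\item If $p=2$, then $\cO$ is the ring of integers of $\Q(\sqrt{-7})$, and
  $\Lambda=\Z[\zeta_7]$. Here $\sigma$ is multiplication by $\zeta_7$, and $\tau$ is
  the ring automorphism $\zeta_7\mapsto\zeta_7^2$, so that $\#\Gamma=21$.
\end{itemize}
Let $K$ be a number field containing $\cO$, equipped with a continuous surjection
$G_K\to\Gamma$. Let $E$ be an elliptic curve over $K$ with $\End E=\cO$, such that
$\cO$ acts on the tangent space through the inclusion $\cO\subset K$, and such that
$E[n^2]\subset E(K)$.
\end{notation}\noindent
The quotient $\Lambda/\pi\Lambda$ is $\F_p$ if $p$ is odd, and $\F_8$ if $p=2$. In
both cases $p$ does not divide $\#\Gamma$, the $\F_p[\Gamma]$-module
$\Lambda/\pi\Lambda$ is simple, the fixed space of $\sigma$ on it is zero, and the
fixed space of $\tau$ has dimension $1$. The contragredient module has the same
properties. The field $K$ is totally imaginary, and by the Weil pairing it contains
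the $n$-th roots of unity.

Put $B=\Lambda\otimes_{\cO}E$, and put
\[
  W=B[\pi],\qquad \Delta=B[\pi^j].
\]
For $i\leq2j$ the $G_K$-module $B[\pi^i]$ is isomorphic to $\Lambda/\pi^i\Lambda$. In
particular $G_K$ acts on $W$, on $\Delta$, and on their Cartier duals through
$\Gamma$.

Let $\nu=1+t+\dots+t^{n-1}\in\Z[t]$, and let $R=\Z[t]/(\nu)$. For
$\chi\in H^1(K,\Z/n\Z)$, let $R(\chi)$ be the group $R$ on which $g\in G_K$ acts as
multiplication by $t^{\chi(g)}$, and put
\[
  A_\chi=R(\chi)\otimes B,\qquad D_\chi=A_\chi[\pi^\infty].
\]
The ring $R\otimes\cO$ acts on $A_\chi$. Since $\nu\equiv(t-1)^{n-1}\bmod p$, the
elements $p$ and $t-1$ act locally nilpotently on $D_\chi$. It follows that every
simple subquotient of the $G_K$-module $D_\chi$ is isomorphic to $W$. Thus no
subquotient of $D_\chi$ has non-zero $G_K$-invariants, and the same is true of the
Cartier duals of its finite submodules.

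The polynomial $\theta=(\nu-n)/(t-1)$ is monic of degree $n-2$, so it is part of a
$\Z$-basis of $R$. In $R$ we have $(t-1)\theta=-n$, and $R/(t-1)R\cong\Z/n\Z$. Hence
the kernel of $t-1$ on $A_\chi$ is $\theta\otimes B[n]$. We view $\Delta$, and with it
$W$, as a submodule of $A_\chi$ by means of the $G_K$-equivariant map
$a\mapsto\theta\otimes a$. We then have an exact sequence
\begin{equation}\label{eq:Delta}
  0\longrightarrow\Delta\longrightarrow D_\chi\xrightarrow{\,t-1\,}D_\chi
  \longrightarrow0.
\end{equation}
For $Z\in\{W,\Delta\}$ we write $\Sel_\chi(Z)=\Sel(Z,A_\chi)$, and we denote the
corresponding dual Selmer group by $\Sel^*_\chi(Z)$. The restriction of $\chi$ to a
decomposition group $G_v$ is denoted by $\chi_v$.

\begin{definition}\label{def:admissible}
Let $\Sigma$ be the finite set consisting of the Archimedean places of $K$, the places
above $p$, the places of bad reduction of $E$, and the places at which $G_K\to\Gamma$
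is ramified. A place $v\notin\Sigma$ is \emph{of type $\sigma$}, respectively \emph{of
type $\tau$}, if its Frobenius in $\Gamma$ is conjugate to $\sigma$, respectively to
$\tau$. A character $G_v\to\Z/n\Z$ is \emph{totally ramified} if it is surjective on
the inertia group. We call $\chi$ \emph{admissible} if $\chi_v=0$ for all
$v\in\Sigma$, and if every place $v$ at which $\chi$ is ramified is either of type
$\sigma$, or of type $\tau$ with $\chi_v$ totally ramified.
\end{definition}

\begin{lemma}\label{lem:conditions}
Let $Z\in\{W,\Delta\}$, let $\chi\in H^1(K,\Z/n\Z)$, and let $v$ be a place of $K$.
\begin{enumerate}[leftmargin=*,label=\upshape{(\alph*)}]
\item\label{it:split} The group $\cL_v(Z,A_\chi)$ depends only on $\chi_v$. If
  $\chi_v=0$, then it equals $\cL_v(Z,B)$.
\item\label{it:ur} If $v\notin\Sigma$ and $\chi_v$ is unramified, then
  $\cL_v(Z,A_\chi)=H^1_{\ur}(K_v,Z)$.
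\item\label{it:sigma} If $v$ is of type $\sigma$, then $H^0(K_v,Z)=H^1(K_v,Z)=0$.
\item\label{it:tau} Suppose that $v$ is of type $\tau$, and put $Z_0=H^0(K_v,Z)$.
  Then $Z_0$ is cyclic of order equal to the exponent of $Z$, and
  $H^1(K_v,Z)=\Hom(G_v,Z_0)$. If $\chi_v$ is totally ramified, then
  $\cL_v(Z,A_\chi)=\{\chi_v\cdot z:z\in Z_0\}$, and
  \[
    H^1(K_v,Z)=H^1_{\ur}(K_v,Z)\oplus\cL_v(Z,A_\chi).
  \]
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion of \ref{it:split} is clear. If $\chi_v=0$, then over $K_v$ the map
$a\mapsto\theta\otimes a$ identifies $B$ with a direct factor of $A_\chi$, which gives
the second. In \ref{it:ur} the variety $A_\chi$ has good reduction at $v$. Part
\ref{it:sigma} follows from \eqref{eq:localorders}, because $\sigma$ has no non-zero
fixed points on $Z$ or on $Z^D$.

Let $v$ be of type $\tau$. Since the order of $\tau$ is prime to $p$, we have
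$Z=Z_0\oplus Z_1$, where $Z_0$ is cyclic of the stated order, and where $Z_1$ and
$Z_1^D$ have no non-zero $G_v$-invariants. By \eqref{eq:localorders}, the group
$H^1(K_v,Z)$ is equal to $\Hom(G_v,Z_0)$ and has order $(\#Z_0)^2$.

Suppose that $\chi_v$ is totally ramified, and first let $Z=\Delta$. As $v$ does not
divide $p$, we have $A_\chi(K_v)\otimes\Q_p/\Z_p=0$, so that $H^1(K_v,D_\chi)$ injects
into $H^1(K_v,A_\chi)$. Therefore $\cL_v(\Delta,A_\chi)$ is the image of
$H^0(K_v,D_\chi)$ under the connecting map of \eqref{eq:Delta}. Some element of the
inertia group acts on $D_\chi$ as $t$, so $H^0(K_v,D_\chi)=\Delta_0$. Let
$z=\theta\otimes a\in\Delta_0$. The group $G_v$ acts on $B[\pi^{2j}]$ through a
quotient of order prime to $p$, so there is a $G_v$-invariant $a'\in B[\pi^{2j}]$ with
$na'=a$. Then $b=-\theta^2\otimes a'$ satisfies $(t-1)b=z$, and for $g\in G_v$ we have
\[
  gb-b=(t^{\chi(g)}-1)b=\chi(g)z,
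\]
because $t$ fixes $z$. This proves the formula for $\cL_v(\Delta,A_\chi)$. The group
$\cL_v(W,A_\chi)$ is the preimage of $\cL_v(\Delta,A_\chi)$ in $\Hom(G_v,W_0)$, and
$\chi_v$ is surjective, so the formula also holds for $W$. In both cases
$\cL_v(Z,A_\chi)$ has order $\#Z_0$ and contains no non-zero unramified class, which
gives the direct sum decomposition.
\end{proof}\noindent
We will also need the size of the local conditions at the places in $\Sigma$. Let $Y$
be $B$ or one of the $A_\chi$, let $i\geq1$, and let $|\cdot|_v$ denote the absolute
values of $K$, normalised so that the product formula holds. Then for every place $v$
we have
\begin{equation}\label{eq:index}
  \frac{\#\cL_v(Y[\pi^i],Y)}{\#H^0(K_v,Y[\pi^i])}
  =\frac{\#\big(Y(K_v)/\pi^iY(K_v)\big)}{\#Y(K_v)[\pi^i]}
  =|\pi|_v^{-i\dim Y}.
\end{equation}
Indeed, if $v$ is complex, then $\pi$ is surjective on $Y(K_v)$ with kernel of order
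$p^{\dim Y}$, and $|\pi|_v=p$. If $v$ is finite, then the middle term does not change
when $Y(K_v)$ is replaced by a $\pi$-stable subgroup of finite index. The logarithm
identifies one such subgroup with a lattice in the tangent space, on which $\pi$ acts
as the scalar $\pi$.

\begin{lemma}\label{lem:balanced}
Let $Z\in\{W,\Delta\}$, and let $\chi$ be admissible. Then
$\#\Sel_\chi(Z)=\#\Sel^*_\chi(Z)$.
\end{lemma}

\begin{proof}
We apply \eqref{eq:GW}. The groups $H^0(K,Z)$ and $H^0(K,Z^D)$ are trivial. By Lemma
\ref{lem:conditions}, the factor at $v$ is $1$ for $v\notin\Sigma$, and for
$v\in\Sigma$ it is given by \eqref{eq:index} with $Y=B$. Since $\pi$ is a unit outside
$\Sigma$, the product of the factors is $1$.
\end{proof}

\begin{proposition}\label{prop:vanishing}
Let $\chi\in H^1(K,\Z/n\Z)$, and suppose that $\Sel_\chi(W)=0$. Then
$\Sel_\chi(\Delta)=0$, the group $A_\chi(K)$ is finite, and
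$\Sha(A_\chi/K)[p^\infty]=0$.
\end{proposition}

\begin{proof}
Let $S$ be the kernel of $H^1(K,D_\chi)\to\prod_vH^1(K_v,A_\chi)$. For every finite
submodule $Z\subset D_\chi$ we have $H^0(K,D_\chi/Z)=0$. Hence $H^1(K,Z)$ embeds in
$H^1(K,D_\chi)$, and $\Sel(Z,A_\chi)$ is its intersection with $S$.

If $S$ is non-zero, then it has a non-zero element $s$ that is killed by $p$ and by
$t-1$. By \eqref{eq:Delta} we have $s\in H^1(K,\Delta)$. The image of $s$ under the map
$H^1(K,\Delta)\to H^1(K,p\Delta)$ induced by multiplication by $p$ is zero, because the
target embeds in $H^1(K,D_\chi)$. Thus $s$ lies in $H^1(K,W)$, and so in
$\Sel_\chi(W)$, a contradiction. We conclude that $S=0$, and hence that
$\Sel_\chi(\Delta)$ and $\Sel(A_\chi[\pi],A_\chi)$ are trivial. By \eqref{eq:descent},
the endomorphism $\pi$ is injective on $\Sha(A_\chi/K)$ and surjective on the finitely
generated $\cO$-module $A_\chi(K)$. In particular, $A_\chi(K)$ is finite.

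It remains to show that $\bar\pi$ is injective on $\Sha(A_\chi/K)$. By \eqref{eq:GW},
\eqref{eq:index}, and the product formula, the dual of the Selmer structure defining
$\Sel(A_\chi[\pi],A_\chi)$ also has trivial Selmer group. Hence $\pi^\vee$ is injective
on $\Sha(A_\chi^\vee/K)$. It therefore suffices to find an isogeny
$\lambda\colon A_\chi\to A_\chi^\vee$ of degree prime to $p$ with
$\lambda\bar\pi=\pi^\vee\lambda$.

The variety $B$ has a polarisation $\lambda_B$ with these two properties. For odd $p$
this is clear, as $B$ is an elliptic curve. For $p=2$ it is obtained from the principal
polarisation of $E$ and the positive definite $\Gamma$-invariant hermitian form
$(x,y)\mapsto\Tr_{\Q(\zeta_7)/\Q(\sqrt{-7})}(x\bar y)$ on $\Lambda$, whose determinant
is a power of $7$. Next, the $\Z$-linear dual of $R$ is the augmentation ideal of
$\Z[t]/(t^n-1)$, which is isomorphic to $R$. Thus there is a $G_K$-equivariant
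isomorphism $u\colon R(\chi)\to\Hom(R(\chi),\Z)$. Since
$A_\chi^\vee=\Hom(R(\chi),\Z)\otimes B^\vee$, we may take $\lambda=u\otimes\lambda_B$.
\end{proof}

\section{Realisation over number fields}\label{sec:nf}\noindent
In this section we prove Theorem \ref{thm:nf}. We keep Notation \ref{not:nf}. The
places of type $\sigma$, at which ramification has no effect on the Selmer groups,
allow us to change the local condition at a single place of type $\tau$. They are
analogous to the silent primes of \cite{MR18}.

\begin{lemma}\label{lem:modify}
Let $\chi$ be admissible, let $v$ be a place of type $\tau$ at which $\chi$ is
unramified, and let $\eta\colon G_v\to\Z/n\Z$ be totally ramified. Then there is an
admissible $\chi'$ with $\chi'_v=\eta$ such that
$\cL_w(Z,A_{\chi'})=\cL_w(Z,A_\chi)$ for all places $w\neq v$ and both
$Z\in\{W,\Delta\}$.
\end{lemma}

\begin{proof}
Let $T$ consist of $v$, the places in $\Sigma$, and the places at which $\chi$ is
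ramified. Only finitely many $x\in H^1(K,\mu_n)=\Hom(G_K,\mu_n)$ are unramified
outside $T$. Each of them cuts out a $p$-extension of $K$, which is linearly disjoint
from the extension with group $\Gamma$. By the Chebotarev density theorem there is
therefore a finite set $Q$ of places of type $\sigma$, disjoint from $T$, such that
each of these $x$ other than $0$ has non-zero restriction to some place in $Q$.

Consider the Selmer structure on $\Z/n\Z$ whose local condition is zero at the places
in $T$, the whole group at the places in $Q$, and the unramified subgroup elsewhere. By
the choice of $Q$, its dual Selmer group is trivial. By \eqref{eq:PT} there is a
character $\chi'$, unramified outside $T\cup Q$, with $\chi'_v=\eta$ and with
$\chi'_w=\chi_w$ for all $w\in T\setminus\{v\}$. It is admissible, and the assertion
about the local conditions follows from parts \ref{it:split}, \ref{it:ur}, and
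\ref{it:sigma} of Lemma \ref{lem:conditions}.
\end{proof}\noindent
Note that totally ramified characters $\eta$ exist at every $v\notin\Sigma$, since $K$
contains the $n$-th roots of unity.

\begin{lemma}\label{lem:Chebotarev}
Let $c\in H^1(K,W)$ and $c^*\in H^1(K,W^D)$ be non-zero. Then there are infinitely many
places $v$ of type $\tau$ with $c_v\neq0$ and $c^*_v\neq0$.
\end{lemma}

\begin{proof}
Choose representing cocycles, again denoted by $c$ and $c^*$, and let $U$ be the kernel
of $G_K\to\Gamma$. Since $p$ does not divide $\#\Gamma$, the restrictions of $c$ and
$c^*$ to $U$ are non-zero equivariant homomorphisms. They are surjective, because $W$
and $W^D$ are simple. The intersection of their kernels is an open normal subgroup of
$G_K$, and both cocycles factor through the quotient $\tilde\Gamma$ by that subgroup.
The group $\tilde\Gamma$ is an extension of $\Gamma$ by a $p$-group $\tilde U$.

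Let $\tilde\tau\in\tilde\Gamma$ be a lift of $\tau$ of order prime to $p$. Both cocycles
are coboundaries on $\langle\tilde\tau\rangle$, so $c(\tilde\tau)\in(\tau-1)W$ and
$c^*(\tilde\tau)\in(\tau-1)W^D$. The preimages in $\tilde U$ of $(\tau-1)W$ under $c$
and of $(\tau-1)W^D$ under $c^*$ are proper subgroups, so some $h\in\tilde U$ lies in
neither. Then $c(h\tilde\tau)=c(h)+c(\tilde\tau)$ is not in $(\tau-1)W$, and similarly
for $c^*$. Every place outside $\Sigma$ that is unramified in $\tilde\Gamma$ and has
Frobenius conjugate to $h\tilde\tau$ has the required properties.
\end{proof}

\begin{proposition}\label{prop:kill}
There is an admissible $\chi$ with $\Sel_\chi(W)=0$.
\end{proposition}

\begin{proof}
The zero character is admissible. Let $\chi$ be an admissible character for which
$\#\Sel_\chi(W)$ is minimal, and suppose that $\Sel_\chi(W)$ has a non-zero element $c$.
By Lemma \ref{lem:balanced} there is a non-zero $c^*\in\Sel^*_\chi(W)$. Let $v$ be a
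place as in Lemma \ref{lem:Chebotarev} at which $\chi$ is unramified, and let $\chi'$ be
as in Lemma \ref{lem:modify}, for any choice of $\eta$.

Let $x\in\Sel_{\chi'}(W)$. We have $\langle x_w,c^*_w\rangle_w=0$ for all $w\neq v$, and
hence by reciprocity also for $w=v$. The class $c^*_v$ generates the group
$H^1_{\ur}(K_v,W^D)$, which has order $p$, so $x_v$ is unramified. By Lemma
\ref{lem:conditions}\ref{it:tau} it follows that $x_v=0$. Thus $\Sel_{\chi'}(W)$ is a
subgroup of $\Sel_\chi(W)$ that does not contain $c$, which contradicts the choice of
$\chi$.
\end{proof}

\begin{proposition}\label{prop:pair}
There are admissible characters $\chi_1$ and $\chi_2$ and a place $v$ of type $\tau$
with the following properties:
\begin{enumerate}[leftmargin=*,label=\upshape{(\alph*)}]
\item the groups $\Sel_{\chi_1}(W)$ and $\Sel_{\chi_2}(W)$ are trivial;
\item at $v$, the character $\chi_1$ is unramified and $\chi_2$ is totally ramified;
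\item for all $w\neq v$ we have $\cL_w(\Delta,A_{\chi_1})=\cL_w(\Delta,A_{\chi_2})$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\chi_1$ be as in Proposition \ref{prop:kill}, and let $v$ be a place of type $\tau$
at which it is unramified. Let $S\subset H^1(K,W)$ be the group of classes $x$ with
$x_w\in\cL_w(W,A_{\chi_1})$ for all $w\neq v$. Since $\Sel_{\chi_1}(W)=0$, the group $S$
embeds in $H^1(K_v,W)/H^1_{\ur}(K_v,W)$. Hence restriction to $G_v$ identifies $S$ with a
subgroup $S_v\subset H^1(K_v,W)$ of order at most $p$.

Let $\eta_1\colon G_v\to\Z/n\Z$ be totally ramified, and let $\eta_2$ be the sum of
$\eta_1$ and a surjective unramified character. Then $\eta_1\cdot W_0$ and
$\eta_2\cdot W_0$, where $W_0=H^0(K_v,W)$, are distinct subgroups of order $p$ of
$H^1(K_v,W)$. Choose $\eta\in\{\eta_1,\eta_2\}$ with $S_v\cap\eta\cdot W_0=0$, and let
$\chi_2$ be obtained from $\chi_1$, $v$, and $\eta$ by Lemma \ref{lem:modify}. By Lemma
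\ref{lem:conditions}\ref{it:tau} we have
$\Sel_{\chi_2}(W)\cong S_v\cap\eta\cdot W_0=0$.
\end{proof}

\begin{proposition}\label{prop:glue}
Let $\chi_1$ and $\chi_2$ be as in Proposition \ref{prop:pair}, and put
\[
  A=(A_{\chi_1}\times A_{\chi_2})/\{(z,-z):z\in\Delta\}.
\]
Then $A(K)$ is finite, and $\Sha(A/K)[p^\infty]\cong\Z/n\Z$.
\end{proposition}

\begin{proof}
Put $Y=A_{\chi_1}\times A_{\chi_2}$ and $Y'=Y/(\Delta\times\Delta)$. The ring $\cO$ acts
on $Y$, on $A$, and on $Y'$, and the $p$-primary part of any $\cO$-module is the direct
sum of its $\pi$-primary and $\bar\pi$-primary parts. By Proposition
\ref{prop:vanishing}, the group $Y(K)$ is finite and $\Sha(Y/K)[p^\infty]=0$. In
particular $A(K)$ and $Y'(K)$ are finite.

The kernel of $Y\to A$ is killed by $\pi^j$, so the endomorphism $\pi^j$ of $A$ factors
through $Y$. Hence $\pi^j$ kills $\Sha(A/K)[p^\infty]$, and this group is $\pi$-primary.
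The endomorphism $t-1$ of $Y$ induces an isogeny $Y'\to Y$ with kernel
$(B[n]/\Delta)^2$, which is killed by $\bar\pi^j$. In the same way it follows that
$\bar\pi^j$ kills $\Sha(Y'/K)[p^\infty]$, so that $\Sha(Y'/K)[\pi^\infty]=0$.

Let $\varphi\colon A\to Y'$ be the quotient map. We identify its kernel with $\Delta$ by
means of the sum map $\Delta\times\Delta\to\Delta$. The previous paragraph shows that
$\Sha(A/K)[p^\infty]=\Sha(A/K)[\varphi]$. The module $Y'[\pi^\infty]$ is a quotient of
$D_{\chi_1}\oplus D_{\chi_2}$, so it has no non-zero $G_K$-invariants. Therefore $\pi$ is
injective, and hence bijective, on the finite group $Y'(K)$. Since $\pi^j$ kills
$Y'(K)/\varphi(A(K))$, this quotient is trivial. By \eqref{eq:descent} we obtain
\[
  \Sha(A/K)[p^\infty]\cong\Sel(\Delta,A).
\]

For every place $w$, the connecting map $Y'(K_w)\to H^1(K_w,\Delta)$ of $\varphi$ is the
composition of the connecting map of $Y\to Y'$ with the sum map. Hence
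\[
  \cL_w(\Delta,A)=\cL_w(\Delta,A_{\chi_1})+\cL_w(\Delta,A_{\chi_2}).
\]
For $w\neq v$ this is $\cL_w(\Delta,A_{\chi_1})$, and for $w=v$ it is the whole of
$H^1(K_v,\Delta)$, by parts \ref{it:ur} and \ref{it:tau} of Lemma \ref{lem:conditions}.
We have $\Sel_{\chi_1}(\Delta)=0$ by Proposition \ref{prop:vanishing}, and then
$\Sel^*_{\chi_1}(\Delta)=0$ by Lemma \ref{lem:balanced}. Now \eqref{eq:PT} and Lemma
\ref{lem:conditions}\ref{it:tau} give
\[
  \Sel(\Delta,A)\cong H^1(K_v,\Delta)/H^1_{\ur}(K_v,\Delta)\cong\Z/n\Z.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nf}]
Mordell--Weil groups and Tate--Shafarevich groups commute with finite products, so we may
assume that $M=\Z/p^j\Z$ with $j\geq1$. By \eqref{eq:Shapiro} we may replace $K$ by any
finite extension. By the theory of complex multiplication we may therefore assume that
$K$ contains $\cO$, and that there is an elliptic curve $E$ over $K$ as in Notation
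\ref{not:nf}. Embed $\Gamma$ in a symmetric group, choose a Galois extension of $K$ with
that symmetric group, and replace $K$ by the fixed field of $\Gamma$. Then there is a
continuous surjection $G_K\to\Gamma$, so all assumptions of Notation \ref{not:nf} hold,
and the theorem follows from Proposition \ref{prop:glue}.
\end{proof}

\begin{remark}
The argument uses the fact that twisting by characters of $p$-power order does not change
the composition factors of the $p$-torsion. For a prime number $\ell\neq p$ it does
change those of the $\ell$-torsion, and this is why we have no control over
$\Sha(A/K)[\ell^\infty]$. Over function fields, the control at all primes comes from
Proposition \ref{prop:cover}, for which we know of no analogue over number fields.
\end{remark}

\end{document}
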